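\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[text={15cm,24cm},top=3cm]{geometry}

\newcommand{\R}{{\mathbb{R}}}
\newcommand{\HH}{{\mathbb{H}}}
\newcommand{\id}{{\mathrm{d}}}
\newcommand{\Bx}{{\mathcal{B}}}
\newcommand{\Ko}{{\mathcal{K}}}
\newcommand{\Cas}{{\mathcal{C}}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\title[The hyperbolic circle problem at almost every centre]{Riesz means and the hyperbolic circle problem at almost every centre}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $\Gamma$ be a Fuchsian group of finite covolume. Selberg counted the points of the orbit $\Gamma z$ in the hyperbolic disc of radius $R$ about $z$ with an error $O(e^{2R/3})$. We show that for almost every $z$ the exponent $2/3$ can be replaced by $5/8+\varepsilon$, for all radii at once, and that some power is saved for all $z$ outside a set of Hausdorff dimension at most $3/2$. The exponent $5/8+\varepsilon$ also holds for the local square mean, where $9/14+\varepsilon$ was known for the modular group. The proof rests on the fact that averaging over a very small disc turns the counting function into a Riesz mean of order $1/2$.
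\end{abstract}
\vspace{1cm}

Let $\Gamma\subset G=PSL_2(\R)$ be a Fuchsian group of finite covolume, acting on the upper half plane $\HH$. We write $d(z,w)$ for the hyperbolic distance, $\id z$ for the hyperbolic area element, and $\Delta$ for the non-negative Laplace operator on $\Gamma\backslash\HH$. The spectrum of $\Delta$ below $1/4$ consists of finitely many eigenvalues $s_j(1-s_j)$, $1/2<s_j\leq 1$, with real orthonormal eigenfunctions $\varphi_j$. The hyperbolic circle problem asks how well the counting function
$$
N(z,R)=\#\{\gamma\in\Gamma \;|\; d(z,\gamma z)\leq R\}
$$
is approximated by
$$
M(z,R)=\sqrt{\pi}\sum_j \frac{\Gamma(s_j-1/2)}{\Gamma(s_j+1)}\,e^{s_jR}\varphi_j(z)^2 .
$$
Put $E=N-M$. Selberg proved that
\begin{equation}\label{selberg}
E(z,R)=O\left(e^{2R/3}\right),
\end{equation}
see \cite[Chapter 12]{Iwaniec} and \cite{LaxPhillips}. The expected exponent is $1/2+\varepsilon$. This is supported by the lower bounds of Phillips and Rudnick \cite{PhillipsRudnick} and by Chamizo's estimates on average over the radius \cite{Chamizo}. To our knowledge the exponent in (\ref{selberg}) has not been lowered for any $\Gamma$ and any $z$. For the version of the problem with two different centres, Chatzakos, Cherubini, Lester and Risager \cite{CCLR} gained a power of $R$ at certain pairs of Heegner points of the modular group.

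More is known on average over the centre. If two centres vary independently, then Parseval's identity applies (see \cite{HillParnovski}). It does not apply to $E(z,R)$, whose spectral expansion involves the squares of the eigenfunctions. For a fixed $f\in C_0^\infty(\HH)$ the estimate
\begin{equation}\label{average}
\int_\HH f(z)E(z,R)\,\id z=O_f\left(e^{\theta_0R}\right)
\end{equation}
was proved by Petridis and Risager \cite{PetridisRisager} for $\Gamma=PSL_2(\mathbb Z)$ and every $\theta_0>7/12$, and by Bir\'o \cite{Biro1} for all $\Gamma$ and every $\theta_0>5/8$. Since $E$ changes sign, (\ref{average}) does not control its size. The best unconditional bound for the size that we know of is also due to Bir\'o \cite{Biro2}. Using class numbers of pairs of quadratic forms he showed that
\begin{equation}\label{biro}
\left(\int_\Omega |E(z,R)|^2\,\id z\right)^{1/2}=O\left(e^{(9/14+\varepsilon)R}\right)
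\quad\textrm{for } \Gamma=PSL_2(\mathbb Z),
\end{equation}
where $\Omega$ is compact. Here the set of bad centres may depend on $R$, so (\ref{biro}) does not improve (\ref{selberg}) at any single centre.

In this paper we lower the exponent in (\ref{biro}), extend the estimate to all groups, and move the supremum over the radius inside the integral. This improves Selberg's exponent at almost every centre.

\begin{thm}\label{main}
Let $\Gamma$ be a Fuchsian group of finite covolume and let $5/8<\theta\leq 2/3$. Then for every compact $\Omega\subset\HH$
\begin{equation}\label{maximal}
\left(\int_\Omega\ \sup_{0\leq r\leq R}|E(z,r)|^2\,\id z\right)^{1/2}=O\left(e^{\theta R}\right),
\quad\textrm{as } R\to+\infty .
\end{equation}
The set of $z\in\HH$ for which the estimate $E(z,R)=O_z(e^{\theta R})$ fails has Hausdorff dimension at most
$$
\frac{9-12\theta}{2-2\theta}<2 .
$$
In particular, for almost every $z$ and every $\varepsilon>0$,
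$$
E(z,R)=O_{z,\varepsilon}\left(e^{(5/8+\varepsilon)R}\right),\quad\textrm{as } R\to+\infty .
$$
\end{thm}

Letting $\theta\to 2/3$, one sees that the centres at which no power is saved in (\ref{selberg}) form a set of dimension at most $3/2$. The theorem gives no information at a prescribed centre, and it does not reach the expected exponent $1/2$.

Any improvement of the range of $\theta$ in (\ref{maximal}) would improve Bir\'o's range in (\ref{average}). The converse also holds.

\begin{thm}\label{transfer}
Suppose that there is a $\theta_0<5/8$ such that (\ref{average}) holds for every $f\in C_0^\infty(\HH)$. Then for every compact $\Omega$ there is a $\theta<5/8$ such that (\ref{maximal}) holds and $E(z,R)=O_z(e^{\theta R})$ for almost every $z\in\Omega$. By \cite{PetridisRisager} this applies to $\Gamma=PSL_2(\mathbb Z)$.
\end{thm}

One step of our proof parallels the scheme that Mroz and Strohmaier \cite{MrozStrohmaier} applied to eigenvalues, with the roles of eigenvalues and lengths interchanged. They mollify a counting function at the scale $1/T$, compute the mollified function from B\'erard's sum over deck transformations \cite{Berard}, and bound what is left by an argument of Safarov \cite{Safarov}. For a Riesz mean of order $k$ this last term carries the factor $T^{-k-1}$ in place of $T^{-1}$.

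Selberg's bound corresponds to $k=0$. The mollified error has size $e^{R/2}T^{1/2}$, and the rest has size $e^RT^{-1}$. After averaging in $z$, the function $N$ behaves like a Riesz mean of order $1/2$ of a counting function of closed geodesics. The rest then has size $e^RT^{-3/2}$, and $T=e^{R/4}$ leads to the exponent $5/8$. The expansion of a fixed average over closed geodesics goes back to Zelditch \cite{Zelditch1} and underlies \cite{Biro1}. What is new here is that the gain persists on discs of radius $e^{-R/8}$, and that the oscillation of $E$ inside such discs is small in $L^2$.

For the first point we count closed geodesics in flow boxes as Margulis did \cite{Margulis}, and use the differential equation for matrix coefficients in the manner of Ratner \cite{Ratner}. (See \cite{JungParkZenz} for recent work on the effective equidistribution of closed geodesics.) For the second we use a Hilbert--Schmidt estimate of the kind familiar from quantum ergodicity \cite{Zelditch2}.

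\section{Proof and main estimates}

Throughout, $R$ is large, $X=e^R$ and $\langle t\rangle=1+|t|$. The centre $z$ ranges over a fixed compact set $\Omega$, and the radius $r$ over an interval $|r-R|\leq C$. Both $\Omega$ and $C$ are arbitrary, and we enlarge them when necessary. Implied constants may depend on them, on $\Gamma$, on the small parameters $\varepsilon,\eta$, and on fixed cut-off functions. For a function $F(z,r)$ we put
$$
\|F\|_*=\Big\|\sup_{|r-R|\leq C}|F(\cdot,r)|\Big\|_{L^2(\Omega)} .
$$

We mollify in both variables. Let $\rho\in C_0^\infty(-1,1)$ be real with $\int\rho=1$, and let $\rho_T(u)=T\rho(Tu)$. The symbol $\ast$ denotes convolution in $r$. We also fix one such function $\tilde\rho$ that is non-negative. Next let $\beta\in C_0^\infty(-1,1)$ be non-negative and equal to $1$ near zero. For $\mu\geq1$ define
$$
A_\mu F(z)=\int_\HH\beta_\mu(z,w)F(w)\,\id w,\qquad \beta_\mu(z,w)=c_\mu\,\beta(\mu\, d(z,w)),
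$$
where $c_\mu\asymp\mu^2$ is chosen so that $A_\mu1=1$. Then
\begin{equation}\label{splitting}
E=A_\mu(E\ast\rho_T)+A_\mu(E-E\ast\rho_T)+(1-A_\mu)E .
\end{equation}
The theorems follow from two estimates for these terms. The first is proved on the spectral side and the second on the geometric side.

\begin{prop}\label{spectral}
For all $T\geq1$ and $\mu\geq1$ we have
\begin{gather}
|E\ast\rho_T(z,r)|\ll RX^{1/2}T^{1/2},\label{pointwise}\\
\|(1-A_\mu)(E\ast\rho_T)\|_*\ll RX^{1/2}\left(T^{1/2}\mu^{-1/2}+T^{1/4}\right).\label{oscillation}
\end{gather}
\end{prop}

\begin{prop}\label{riesz}
Let $\varepsilon>0$, let $m\geq\max(4,1/\varepsilon)$ be an integer, and suppose that $\int u^j\rho(u)\,\id u=0$ for $1\leq j<m$. If $\mu\geq1$ and $\max(X^{1/4},X^\varepsilon\mu^2)\leq T\leq X$, then
$$
|A_\mu(E-E\ast\rho_T)(z,r)|\ll RX^{5/8}\left(X^{1/8}+\mu\right)T^{-1/2}.
$$
\end{prop}

Before proving the propositions we deduce the theorems. The function $N$ is non-decreasing in $r$, and $|d(z,\gamma z)-d(z',\gamma z')|\leq2d(z,z')$. If $T_1\geq1$ and $d(z,z')\leq1/T_1$, then
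$$
N\ast\tilde\rho_{T_1}(z',r-3/T_1)\leq N(z,r)\leq N\ast\tilde\rho_{T_1}(z',r+3/T_1).
$$
The first derivatives of $M$ are $O(X)$, so
\begin{equation}\label{tauber}
|E(z,r)|\leq\max_\pm|E\ast\tilde\rho_{T_1}(z',r\pm3/T_1)|+O(X/T_1).
\end{equation}

\medskip
{\bf Proof of Theorem \ref{main}:}\\
Let $0<\varepsilon<\theta-5/8$ and choose
$$
\mu=X^{\theta-1/2-\varepsilon},\qquad T=X^\varepsilon\mu^2,\qquad T_1=X^{1-\theta}.
$$
Then $\mu\geq X^{1/8}$. By (\ref{pointwise}) and Proposition \ref{riesz}, the first two terms in (\ref{splitting}) are bounded pointwise by a multiple of $RX^{\theta-\varepsilon/2}+RX^{5/8}\ll X^\theta$. Put
$$
W(z)=\sup_{|r-R|\leq2}|(1-A_\mu)(E\ast\tilde\rho_{T_1})(z,r)| .
$$
Since $\theta\leq2/3$, estimate (\ref{oscillation}) gives
$$
\|W\|_{L^2(\Omega)}\ll R\left(X^{5/4-\theta+\varepsilon/2}+X^{3/4-\theta/4}\right)\ll X^{5/4-\theta+\varepsilon}.
$$
We convolve (\ref{splitting}) with $\tilde\rho_{T_1}$ and insert the result into (\ref{tauber}). This yields a constant $C_0$ such that
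\begin{equation}\label{control}
\sup_{R\leq r\leq R+1}|E(z,r)|\leq W(z')+C_0X^\theta\quad\textrm{whenever } d(z,z')\leq1/T_1 .
\end{equation}
As $5/4-\theta+\varepsilon<\theta$, taking $z'=z$ and summing over integers $R$ proves (\ref{maximal}).

Let $Z_R$ be the set of $z\in\Omega$ at which the left hand side of (\ref{control}) exceeds $(C_0+1)X^\theta$. Then $W\geq X^\theta$ on the disc of radius $1/T_1$ about each point of $Z_R$. A maximal $2/T_1$-separated subset of $Z_R$ therefore has
$$
O\left(T_1^2X^{-2\theta}\|W\|^2_{L^2}\right)=O\left(X^{9/2-6\theta+2\varepsilon}\right)
$$
elements, and the discs of radius $2X^{\theta-1}$ about them cover $Z_R$. A point of $\Omega$ at which $E(z,R)=O(e^{\theta R})$ fails lies in $Z_R$ for infinitely many integers $R$. The set of these points has vanishing $\alpha$-dimensional Hausdorff measure as soon as $\alpha(1-\theta)>9/2-6\theta+2\varepsilon$. Letting $\varepsilon\to0$ gives the bound for the dimension. The last assertion follows by taking a sequence of exponents $\theta$ decreasing to $5/8$.\qed

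\medskip
{\bf Proof of Theorem \ref{transfer}:}\\
Apply the uniform boundedness principle on the Fr\'echet space of smooth functions supported in a compact neighbourhood of $\Omega$. It gives an integer $n$ such that the implied constant in (\ref{average}) is $O(\|f\|_{C^n})$. Hence $|A_\mu E|\ll\mu^{n+2}X^{\theta_0}$. Choose $0<\eta<1/50$ with $\theta_0+8\eta(n+2)<5/8-\eta$, and put
$$
\mu_0=X^{8\eta},\qquad\mu_1=X^{1/8+2\eta},\qquad T=X^{1/4+6\eta},\qquad T_1=X^{3/8+\eta}.
$$
We refine (\ref{splitting}) to
$$
E=A_{\mu_0}E+(A_{\mu_1}-A_{\mu_0})(E\ast\rho_T)+(A_{\mu_1}-A_{\mu_0})(E-E\ast\rho_T)+(1-A_{\mu_1})E .
$$
Each of the first three terms has norm $\|\cdot\|_*\ll RX^{5/8-\eta}$. This follows from the choice of $\eta$, from (\ref{oscillation}), and from Proposition \ref{riesz} with $\varepsilon=2\eta$, respectively. After convolution with $\tilde\rho_{T_1}$ the last term has norm $O(RX^{5/8-\eta/2})$, by (\ref{oscillation}). Now (\ref{tauber}) gives $\|E\|_*\ll RX^{5/8-\eta/2}$. Summation over integers $R$ and the Borel--Cantelli lemma prove the theorem with $\theta=5/8-\eta/3$.\qed

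\medskip
For Proposition \ref{spectral} we recall some facts from \cite[Chapters 1 and 7]{Iwaniec}. The spherical functions of $\HH$ are
$$
\omega_t(r)=\frac1{\pi\sqrt2}\int_{-r}^r\frac{e^{itu}\,\id u}{\sqrt{\cosh r-\cosh u}},
$$
and $|\omega_t|\leq1$ for real $t$. Substituting $u=rv$ and separating the two endpoints, one finds for $t\geq0$ and $0<r\leq2$ that
\begin{equation}\label{spherical}
\omega_t(r)=\mathrm{Re}\left(e^{itr}\alpha_0(t,r)\right),\qquad
|\partial_r^j\alpha_0(t,r)|\ll r^{-j}\langle tr\rangle^{-1/2},\quad j=0,1 .
\end{equation}
A compactly supported radial kernel $\kappa(z,w)=\kappa(d(z,w))$ acts on eigenfunctions of eigenvalue $1/4+t^2$ as multiplication by its Selberg transform $\hat\kappa(t)$. For smooth kernels
$$
\hat\kappa(t)=2\pi\int_0^\infty\kappa(r)\omega_t(r)\sinh r\,\id r,\qquad
\kappa(r)=\frac1{2\pi}\int_0^\infty\hat\kappa(t)\omega_t(r)\,t\tanh(\pi t)\,\id t .
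$$

Parametrize the spectrum of $\Delta$ in $[1/4,\infty)$ by $1/4+t^2$, $t\geq0$. If $\chi$ is a bounded Borel function of $t$ with compact support, let $Y_\chi(z,w)$ be the kernel of the corresponding spectral multiplier, Eisenstein series included. There are positive measures $\sigma_z$ on $[0,\infty)$ such that
$$
Y_\chi(z,z)=\int\chi\,\id\sigma_z,\qquad\int_{\Gamma\backslash\HH}|Y_\chi(z,w)|^2\,\id w=\int|\chi|^2\,\id\sigma_z .
$$
For smooth $\kappa$ the pre-trace formula reads
\begin{equation}\label{pretrace}
\sum_{\gamma\in\Gamma}\kappa(z,\gamma z)=\sum_j\hat\kappa\big(i(s_j-\tfrac12)\big)\varphi_j(z)^2+\int\hat\kappa\,\id\sigma_z .
\end{equation}

The next lemma says that the local spectral function of a unit window has some regularity in $z$.

\begin{lem}\label{window}
Let $k\geq1$ and $\mu\geq1$. Let $\chi$ be supported in $[k-1,k]$ with $|\chi|\leq1$, and put $F(z)=\int\chi\,\id\sigma_z$. Then $|F|\ll k$ on $\Omega$, and
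$$
\|(1-A_\mu)F\|_{L^2(\Omega)}\ll k\mu^{-1/2}+k^{3/4}.
$$
\end{lem}

\begin{proof}
Fix an even Schwartz function $\psi_0\geq0$ with $\psi_0\geq1$ on $[-1,1]$ and with Fourier transform supported in $[-1,1]$. Then $\psi(t)=\psi_0(t-k)+\psi_0(t+k)$ is the Selberg transform of a smooth real kernel $\kappa$ supported in $d\leq1$, and $|\kappa|\ll k$. Formula (\ref{pretrace}) gives $\sigma_z([k-1,k])\ll k$, which proves the first assertion.

Let $f\in L^2(\HH)$ be supported in $\Omega$ with $\|f\|=1$, and put $f_1=(1-A_\mu)f$. Applying $\kappa$ to both variables of $Y_{\chi/\psi^2}$ gives $Y_\chi$. Hence
$$
\int_\HH f\,(1-A_\mu)F\,\id z=\iint Y_{\chi/\psi^2}(v,w)Q(v,w)\,\id v\,\id w,
$$
where
$$
Q(v,w)=\int_\HH f_1(z)\kappa(z,v)\kappa(z,w)\,\id z .
$$
The function $Q$ is supported in a fixed compact subset of $\HH\times\HH$, on which $Y_{\chi/\psi^2}$ has $L^2$-norm $O(k^{1/2})$. It therefore suffices to show that $\|Q\|^2_{L^2}\ll k/\mu+k^{1/2}$.

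Let $\kappa_2$ be the kernel with transform $\psi^2$, which is supported in $d\leq2$. Let $q(\nu)$ be the Selberg transform of its pointwise square $\kappa_2^2$. By Plancherel's theorem on $\HH$,
$$
\|Q\|_{L^2}^2=\iint f_1(z)\overline{f_1(z')}\,\kappa_2(z,z')^2\,\id z\,\id z'\leq\sup_{\nu\geq0}|1-\hat\beta_\mu(\nu)|^2\,|q(\nu)| .
$$
We have $|1-\omega_\nu(r)|\ll\langle\nu\rangle r$ for $r\leq1$, and so $|1-\hat\beta_\mu(\nu)|\ll\min(1,\langle\nu\rangle/\mu)$. It remains to prove that
\begin{equation}\label{square}
|q(\nu)|\ll k\langle\nu\rangle^{-1}+k^{1/2}.
\end{equation}
The inversion formula and (\ref{spherical}) show that $\kappa_2(r)=\mathrm{Re}(e^{ikr}\alpha_1(r))$ for $0<r\leq2$, with $|\partial_r^j\alpha_1|\ll k^{1/2}r^{-1/2-j}$ for $j=0,1$. Taking absolute values in the integral for $q$ gives $|q(\nu)|\ll k\langle\nu\rangle^{-1/2}$. This proves (\ref{square}) for $\nu\leq1$ and for $\nu\geq k$.

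If $1\leq\nu\leq k$, then the range $r\leq1/\nu$ contributes $O(k/\nu)$. On $[1/\nu,2]$ the integrand is a sum of terms $e^{i\xi r}B(r)$ with $|\xi|\in\{\nu,2k\pm\nu\}$ and $|\partial_r^jB|\ll k\nu^{-1/2}r^{-1/2-j}$ for $j=0,1$. Since $|\xi|\geq\nu$, one integration by parts bounds each of them by $O(k/\nu)$.
\end{proof}

{\bf Proof of Proposition \ref{spectral}:}\\
Put $b(x)=(1-e^{-x})^{1/2}$ for $x\geq0$. The characteristic function of $d\leq r$ has the Selberg transform
$$
h_r(t)=2\sqrt2\int_{-r}^r\sqrt{\cosh r-\cosh u}\;e^{itu}\,\id u=2e^{r/2}\int_{-r}^rb(r+u)b(r-u)e^{itu}\,\id u .
$$
The substitution $u=r-x$ gives
\begin{equation}\label{small}
h_r\big(i(s_j-\tfrac12)\big)=\sqrt\pi\,\frac{\Gamma(s_j-1/2)}{\Gamma(s_j+1)}\,e^{s_jr}+O(e^{r/2}).
\end{equation}
Choose a smooth real function $\zeta$ that vanishes on $(-\infty,-1]$ and satisfies $\zeta(u)+\zeta(-u)=1$. For real $t$ we then have $h_r(t)=\mathrm{Re}(e^{itr}\alpha(r,t))$, where
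$$
\alpha(r,t)=4e^{r/2}\int_0^{r+1}\zeta(r-x)b(2r-x)b(x)e^{-itx}\,\id x .
$$
The only singularity of the integrand is the square root at $x=0$. Hence
\begin{equation}\label{tempered}
|\partial_r^j\alpha(r,t)|\ll_j re^{r/2}\langle t\rangle^{-3/2},\qquad r\geq2 .
\end{equation}

We apply (\ref{pretrace}) to the smooth kernel obtained by convolving the characteristic function of $d\leq r$ with $\rho_T$. By (\ref{small}),
$$
E\ast\rho_T(z,r)=\mathrm{Re}\sum_{k=1}^\infty e^{ikr}F_k(z,r)+O(X^{1/2}),
$$
where
$$
F_k(z,r)=\int_{[k-1,k)}e^{i(t-k)r}\left(\int e^{-itu}\alpha(r-u,t)\rho_T(u)\,\id u\right)\id\sigma_z(t).
$$
Integrate by parts twice in $u$ when $t\geq T$, and use (\ref{tempered}). This shows that both $F_k$ and $\partial_rF_k$ have the form $\int\chi\,\id\sigma_z$, with $\chi$ supported in $[k-1,k]$ and
$$
|\chi|\ll B_k:=RX^{1/2}k^{-3/2}\langle k/T\rangle^{-2}.
$$
The first part of Lemma \ref{window} gives $|F_k|\ll kB_k$, and summation over $k$ proves (\ref{pointwise}).

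The supremum of a function of $r$ on our interval is bounded by a multiple of the sum of the $L^1$-norms of the function and of its derivative. Minkowski's inequality and the second part of Lemma \ref{window} therefore give
$$
\|(1-A_\mu)F_k\|_*\ll B_k\left(k\mu^{-1/2}+k^{3/4}\right).
$$
Summation over $k$ proves (\ref{oscillation}).\qed

\medskip
For Proposition \ref{riesz} we need an upper bound for the number of closed geodesics that pass through a small disc and have almost the same length. Let
$$
H=\begin{pmatrix}1/2&0\\0&-1/2\end{pmatrix},\qquad
U=\begin{pmatrix}0&1\\0&0\end{pmatrix},\qquad
V=\begin{pmatrix}0&0\\1&0\end{pmatrix},
$$
and put $a_t=e^{tH}$, $n_x^+=e^{xU}$, $n_y^-=e^{yV}$. We identify $G$ with the unit tangent bundle of $\HH$, so that right multiplication by $a_t$ is the geodesic flow. We have
$$
a_tn_x^+a_{-t}=n^+_{xe^t},\qquad a_tn_y^-a_{-t}=n^-_{ye^{-t}},\qquad
n_y^-n_x^+=n^+_{x/(1+xy)}\,n^-_{y(1+xy)}\,a_{-2\log(1+xy)} .
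$$
For small $\delta$ the boxes
$$
\Bx(\delta)=\{n_x^+n_y^-a_t \;|\; |x|\leq\delta,\ |y|\leq\delta,\ |t|\leq\delta^2\}
$$
therefore satisfy $\Bx(\delta)^{\pm1}\Bx(\delta)\subset\Bx(C\delta)$. In the coordinates $(x,y,t)$ the Haar measure has a smooth positive density, and the left invariant vector fields are
\begin{equation}\label{fields}
H=\partial_t,\qquad U=e^t(\partial_x+y^2\partial_y-2y\partial_t),\qquad V=e^{-t}\partial_y .
\end{equation}

By a \emph{box function} of scale $\delta$ we mean a function on $\Gamma\backslash G$ of the form
$$
\phi(u)=\sum_{\gamma\in\Gamma}\phi_0(g^{-1}\gamma u),\qquad\phi_0(n_x^+n_y^-a_t)=\Phi(x/\delta,y/\delta,t/\delta^2).
$$
Here $g$ ranges over a compact subset of $G$, the function $\Phi$ ranges over a bounded subset of $C_0^\infty(\R^3)$, and $\phi_0$ is extended by zero. Then $\|\phi\|^2\ll\delta^4$, and by (\ref{fields}) the functions $\delta U\phi$ and $\delta V\phi$ are again box functions. Let $\pi$ be the right regular representation on $L^2(\Gamma\backslash G)$.

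\begin{lem}\label{mixing}
Let $\phi$ be a box function of small scale $\delta$. There is a linear combination $p(t)$ of the functions $e^{-(1-s_j)t}$ such that
$$
\langle\pi(a_t)\phi,\phi\rangle=p(t)+O\left(\delta^4\,te^{-t/2}\right),\qquad t\geq\log(1+\delta^{-2}).
$$
\end{lem}

\begin{proof}
Put $\Lambda=\delta^{-2}$ and let $\Cas=-(H^2+H+VU)$ be the Casimir operator. By Bargmann's classification \cite{Lang}, its spectrum consists of a subset of $[1/4,\infty)$ and of numbers $s(1-s)$, where $s$ is one of the $s_j$ or a positive integer. Decompose $\pi$ into a direct integral over this spectrum, with base measure $\mathfrak m$. For a spectral value $\lambda$ put $\tau=1+|\lambda|^{1/2}$ and
$$
\Ko_\lambda(t)=\langle\pi(a_t)\phi_\lambda,\phi_\lambda\rangle,\qquad
w_\lambda=\|\phi_\lambda\|^2+\|\delta U\phi_\lambda\|^2+\|\delta V\phi_\lambda\|^2 .
$$
Since $\pi(a_t)V=e^{-t}V\pi(a_t)$, we have
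$$
\Ko_\lambda''+\Ko_\lambda'+\lambda\Ko_\lambda=e^{-t}\langle\pi(a_t)U\phi_\lambda,V\phi_\lambda\rangle .
$$
Let $t_0=\log(1+\Lambda/\tau)$. For $t\geq t_0$ the right hand side is bounded by $\tau e^{-(t-t_0)}w_\lambda$. Moreover $|\Ko_\lambda|\leq w_\lambda$ everywhere. The equation and Taylor's formula on an interval of length $1/(2\tau)$ then give $|\Ko_\lambda'(t_0)|\ll\tau w_\lambda$.

If $\lambda=1/4+\nu^2$ with $\nu\geq0$, then $|\nu^{-1}\sin\nu u|\ll(1+u)/\tau$ for $u\geq0$. Variation of constants gives
$$
|\Ko_\lambda(t)|\ll(1+t)e^{-(t-t_0)/2}w_\lambda,\qquad t\geq t_0 .
$$
If $\lambda=s(1-s)$ with $s>1/2$, then the differential operator factors as $(\partial_t+s)(\partial_t+1-s)$. Integrating the first factor from $t_0$ gives
$$
|\Ko_\lambda'+(1-s)\Ko_\lambda|\ll\tau e^{-(t-t_0)/2}w_\lambda .
$$
Integrating the second from $+\infty$, and using that $\tau/(s-1/2)$ is bounded on the spectrum, gives
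$$
\Ko_\lambda(t)=C_\lambda e^{-(1-s)t}+O\left(e^{-(t-t_0)/2}w_\lambda\right).
$$
For $s>1$ we have $C_\lambda=0$, because $\Ko_\lambda$ is bounded. The lemma will thus follow from
\begin{equation}\label{mass}
\int(1+\Lambda/\tau)^{1/2}w_\lambda\,\id\mathfrak m(\lambda)\ll\delta^4 .
\end{equation}

Let $P_\xi$ be the spectral projection of the self-adjoint operator $iH$ onto $[-\xi,\xi]$. For $1\leq\xi\leq\Lambda$ the function $\xi\int_0^{1/\xi}\phi_0(ua_t)\,\id t$ is $O(\xi/\Lambda)$. It is supported in a bounded set of measure $O(\delta^2/\xi)$. Also $|\xi\int_0^{1/\xi}e^{itx}\,\id t|\geq1/2$ for $|x|\leq\xi$. Hence every box function satisfies
\begin{equation}\label{low}
\|P_\xi\phi\|^2\ll\delta^4\xi/\Lambda .
\end{equation}
For $\xi>\Lambda$ this is trivial.

Let $\tau_1\geq1$, and let $\Pi$ be the spectral projection of $\Cas$ onto $[-\tau_1^2,\tau_1^2]$. It commutes with $P_\xi$. If $\xi\geq2\tau_1$, then $|H^2+H+\Cas|\geq\xi^2/2$ on the range of $\Pi(P_{2\xi}-P_\xi)$. Now $(H^2+H+\Cas)\phi=-VU\phi$, and $\delta^2VU\phi$ is a box function. By (\ref{low}),
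$$
\|\Pi(P_{2\xi}-P_\xi)\phi\|^2\leq4\xi^{-4}\|P_{2\xi}VU\phi\|^2\ll\delta^4\Lambda\xi^{-3}.
$$
We sum this over $\xi=2^l\xi_0$, $l\geq0$, where $\xi_0=2\tau_1+\Lambda^{1/2}$, and add (\ref{low}) for $\xi=\xi_0$. The result is
$$
\|\Pi\phi\|^2\ll\delta^4\left(\tau_1/\Lambda+\Lambda^{-1/2}\right).
$$
The same bound holds for $\delta U\phi$ and $\delta V\phi$. The range $\tau\geq\Lambda$ contributes $O(\delta^4)$ to (\ref{mass}). The remaining range contributes at most a multiple of
$$
\delta^4\sum_{\tau_1=2^l\leq2\Lambda}(\Lambda/\tau_1)^{1/2}\left(\tau_1/\Lambda+\Lambda^{-1/2}\right)\ll\delta^4 . \qedhere
$$
\end{proof}

\begin{lem}\label{geodesics}
Let $z\in\Omega$ and $\delta=e^{-R/8}$. The number of hyperbolic $\gamma\in\Gamma$ whose axis passes within distance $\delta$ of $z$, and whose translation length $\ell$ satisfies $|\ell-R|\leq\delta^2$, is $O(Re^{5R/8})$.
\end{lem}

\begin{proof}
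Choose $O(\delta^{-1})$ elements $g\in G$ that are $\delta$-dense among the unit vectors at $z$, and write $\gamma^g=g^{-1}\gamma g$. The oriented axis of each $\gamma$ in question has a tangent vector within $O(\delta)$ of one of these $g$. For that $g$ we have
\begin{equation}\label{conjugate}
\gamma^g=u_*a_\ell u_*^{-1},\qquad u_*\in\Bx(C\delta),\qquad|\ell-R|\leq\delta^2 .
\end{equation}
Here we used that the $a_t$-component of the conjugating element commutes with $a_\ell$. It suffices to show that for fixed $g$ there are $O(R\delta^{-4})$ elements $\gamma$ satisfying (\ref{conjugate}).

Let $\phi$ be a box function based at $g$, with $\Phi\geq0$ equal to $1$ on a sufficiently large cube. Unfolding gives
$$
\Ko(t):=\langle\pi(a_t)\phi,\phi\rangle=\sum_{\gamma\in\Gamma}\Ko_\gamma(t),\qquad
\Ko_\gamma(t)=\int_G\phi_0\big((\gamma^g)^{-1}ua_t\big)\phi_0(u)\,\id u\geq0 .
$$
If (\ref{conjugate}) holds and $t=R$, then the integrand equals $1$ at $u=u_*n_x^+n_y^-a_v$ whenever $|x|\leq\delta$, $|y|\leq\delta e^{-\ell}$ and $|v|\leq\delta^2$. Thus $\Ko_\gamma(R)\gg\delta^4e^{-R}=\delta^{12}$, and we have to prove that $\Ko(R)\ll R\delta^8$.

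By Lemma \ref{mixing} we have $\Ko=p+O(R\delta^8)$ on $[R,R+1]$. The function $p$ lies in a fixed finite dimensional space that is invariant under translations. Therefore $|p(R)|\ll\int_R^{R+1}|p|\,\id t$. As $\Ko\geq0$, it is enough to show that
\begin{equation}\label{coarse}
\int_R^{R+1}\Ko(t)\,\id t\ll\delta^8 .
\end{equation}

Suppose that $\gamma$ contributes to (\ref{coarse}). Then $\gamma^g=u_0a_{t_0}u_1^{-1}$ with $u_0,u_1\in\mathrm{supp}\,\phi_0$ and $t_0\in[R,R+1]$. If the integrand of $\Ko_\gamma(t)$ is non-zero at $u=u_0u'$, then both $u'=n_x^+n_y^-a_v$ and
$$
a_{-t_0}u'a_t=n^+_{xe^{-t_0}}\,n^-_{ye^{t_0}}\,a_{v+t-t_0}
$$
lie in $\Bx(C\delta)$. This forces $|y|\ll\delta e^{-R}$ and $|t-t_0|\ll\delta^2$. The contribution of $\gamma$ is therefore $O(\delta^6e^{-R})=O(\delta^{14})$.

It remains to see that $O(\delta^{-6})$ elements contribute. Put $L=R/8$ and $z_\pm=ga_{\pm L}i\in\HH$. The sets $a_{\mp L}\Bx(C\delta)a_{\pm L}$ are bounded. Hence every contributing $\gamma$ satisfies $d(z_+,\gamma z_-)\leq r_0-2$ for some fixed $r_0=3R/4+O(1)$.

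Let $f_\pm$ be the $\Gamma$-periodizations of the characteristic functions of the unit discs about $z_\pm$. The number of these $\gamma$ is at most a multiple of $\langle Jf_-,f_+\rangle$, where $J$ is the operator whose kernel is the characteristic function of $d\leq r_0$. The points $z_\pm$ lie within distance $L$ of $\Omega$, so their height in any cusp is $O(e^L)$. This gives $\|f_\pm\|^2\ll e^L$. It also gives $|\langle f_\pm,\varphi_j\rangle|\ll e^{(1-s_j)L}$, because $\varphi_j$ grows in a cusp at most like the power $1-s_j$ of the height \cite[Chapter 3]{Iwaniec}. By (\ref{small}) and (\ref{tempered}),
$$
\langle Jf_-,f_+\rangle\ll\sum_je^{s_jr_0+2(1-s_j)L}+Re^{r_0/2+L}\ll e^{3R/4}=\delta^{-6}.
$$
This proves (\ref{coarse}).
\end{proof}

{\bf Proof of Proposition \ref{riesz}:}\\
If $F$ is a function of the radius that is $m$ times differentiable near $r$, then the vanishing moments of $\rho$ give
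\begin{equation}\label{taylor}
|F-F\ast\rho_T|(r)\ll T^{-m}\sup_{|u-r|\leq1/T}|F^{(m)}(u)| .
\end{equation}
In particular $M-M\ast\rho_T=O(XT^{-m})=O(1)$, so we may replace $E$ by $N$. With $D_\gamma(w)=d(w,\gamma w)$ we have
$$
A_\mu N(z,u)=\sum_{\gamma\in\Gamma}F_\gamma(u),\qquad F_\gamma(u)=\int_{D_\gamma(w)\leq u}\beta_\mu(z,w)\,\id w .
$$
The difference $F_\gamma-F_\gamma\ast\rho_T$ vanishes at $r$ unless $|D_\gamma(z)-r|\leq3$. There are $O(X)$ such $\gamma$, and from now on we consider only these. On the support of $\beta_\mu(z,\cdot)$ the function $D_\gamma$ is then large, and its derivatives of each positive order are bounded uniformly in $\gamma$.

By \cite[Theorem 7.35.1]{Beardon}, the function $\sinh(D_\gamma/2)$ is a constant multiple of $\cosh x$, $\sinh x$ or $e^x$, according as $\gamma$ is hyperbolic, elliptic or parabolic. Here $x$ is, respectively, the signed distance to the axis, the distance to the fixed point, or a Busemann function. In the three cases $|\nabla D_\gamma|$ equals $2\tanh(D_\gamma/2)$ times $|\tanh x|$, $\coth x$ and $1$.

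Suppose first that $\gamma$ is not hyperbolic, or that its axis has distance at least $2/\mu$ from $z$. Then $|\nabla D_\gamma|\gg1/\mu$ on the support of $\beta_\mu(z,\cdot)$. By the coarea formula and the divergence theorem,
$$
F_\gamma^{(m)}(u)=\int_{D_\gamma\leq u}\mathcal L^m\beta_\mu(z,\cdot)\,\id w,\qquad
\mathcal Lf=\mathrm{div}\left(f\,\frac{\nabla D_\gamma}{|\nabla D_\gamma|^2}\right).
$$
Derivatives of order $j$ of the vector field in $\mathcal L$ are $O(\mu^{1+j})$, and those of $\beta_\mu$ are $O(\mu^{2+j})$. Hence $F_\gamma^{(m)}\ll\mu^{2m}$. By (\ref{taylor}) all these $\gamma$ together contribute $O(X(\mu^2/T)^m)=O(1)$.

Now let $\gamma$ be hyperbolic with axis at distance less than $2/\mu$ from $z$. Its translation length is $\ell=r+O(1)$. Use Fermi coordinates about the axis, and let $f(x)$ be the integral of $\beta_\mu(z,\cdot)$ along the curve at signed distance $x$ from it. Then $f$ is supported in $|x|\leq3/\mu$ and $f^{(j)}\ll\mu^{1+j}$. We have $F_\gamma(u)=0$ for $u\leq\ell$, and
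$$
F_\gamma(u)=\int_{-S(u)}^{S(u)}f(x)\,\id x,\qquad\cosh S(u)=\frac{\sinh(u/2)}{\sinh(\ell/2)},\qquad u\geq\ell .
$$
For bounded $u-\ell$ the function $S(u)$ is $(u-\ell)^{1/2}$ times a smooth function that is bounded below and has bounded derivatives, uniformly in $\ell$. Thus $F_\gamma$ has the singularity of a Riesz kernel of order $1/2$. The derivatives of $F_\gamma$ are supported where $\mu(u-\ell)^{1/2}\ll1$, so the chain rule gives
$$
|F_\gamma^{(j)}(u)|\ll\mu(u-\ell)^{1/2-j},\qquad u>\ell,\quad j\geq0 .
$$
We use this with $j=0$ if $|r-\ell|\leq2/T$, and with $j=m$ together with (\ref{taylor}) otherwise. Since $T\geq X^{1/4}$, we obtain
\begin{equation}\label{gain}
|F_\gamma-F_\gamma\ast\rho_T|(r)\ll\mu T^{-1/2}\langle T(r-\ell)\rangle^{-2}\leq\mu T^{-1/2}\langle X^{1/4}(r-\ell)\rangle^{-2}.
\end{equation}

The axis of each such $\gamma$ meets the circle of radius $2/\mu$ about $z$. This circle is covered by $O(1+X^{1/8}/\mu)$ discs of radius comparable to $X^{-1/8}$. By Lemma \ref{geodesics}, the number of these $\gamma$ with $\ell$ in any given interval of length $X^{-1/4}$ is $O((1+X^{1/8}/\mu)RX^{5/8})$. Summing (\ref{gain}) over consecutive intervals of this length gives
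$$
|A_\mu(N-N\ast\rho_T)(z,r)|\ll RX^{5/8}\left(X^{1/8}+\mu\right)T^{-1/2}+1 .
$$
Since $T\leq X$, the first term dominates, and the proposition follows.\qed

\end{document}
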